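\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{times,fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\inp}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\mincut}{mincut}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\flip}{flip}
\DeclareMathOperator{\cross}{cross}

\title{Flow Sparsifiers of Constant Quality Require Superpolynomial Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A flow sparsifier of quality $Q$ replaces a network with $k$ terminals by a smaller network that supports the same multicommodity flows between the terminals, up to a factor of $Q$. Quality $O(\log k/\log\log k)$ can be achieved using the terminals alone. A basic open question in graph compression is whether $\poly(k)$ additional vertices bring the quality down to a constant, or even to $1+\eps$.

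We answer this question in the negative. For every $1\le Q\le O((\log k)^{1/3})$, some networks have no flow sparsifier of quality $Q$ with fewer than $\exp(k^{\Omega(1/Q^2)})$ vertices. For every fixed quality below $2$ the bound is $2^{\Omega(k)}$. For cut sparsifiers of quality $1+\eps$, where $\eps\ge 1/\sqrt{k}$, we prove a lower bound of $\exp(\Omega(\log(2\eps^2k)/\eps^2))$, which rules out size $\poly(k/\eps)$.

The proofs use the encoding method developed for lower bounds on dimensionality reduction. They therefore apply to every construction of sparsifiers, and also to arbitrary data structures.
\end{abstract}

\section{Introduction}

Many network problems concern only a small set of terminals inside a very large graph. The aim of vertex sparsification is to discard most of the graph while retaining its behavior on the terminals, so that later computations can be run on an object whose size depends only on the number $k$ of terminals.

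The approximate form of this problem was introduced by Moitra \cite{Moi09} for cuts and by Leighton and Moitra \cite{LM10} for multicommodity flows. A network on the terminals alone can preserve both within a factor of $O(\log k/\log\log k)$ \cite{Moi09,LM10,CLLM10,EGK14,MM10}, and for such networks a factor of $(\log k)^{\Omega(1)}$ is unavoidable \cite{CLLM10,EGK14,MM10}. To obtain a constant factor one must allow some non-terminal vertices, called Steiner vertices. The question is how many.

\paragraph*{Sparsifiers and sketches}
A \emph{network} is a finite undirected graph with nonnegative edge capacities and a set $T$ of $k$ terminals. A \emph{demand} $d$ assigns nonnegative numbers, not all zero, to the pairs of terminals. We write $\lambda_G(d)$ for the largest $\lambda$ such that $\lambda d$ can be routed in $G$ as a fractional multicommodity flow. For $S\subseteq T$ we write $\mincut_G(S)$ for the least capacity of a cut that separates $S$ from $T\setminus S$.

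\begin{definition}[Sparsifiers]
Let $G$ and $H$ be networks with the same terminals, and let $Q\ge1$. We call $H$ a \emph{flow sparsifier} of $G$ of quality $Q$ if
\[\lambda_G(d)\le\lambda_H(d)\le Q\cdot\lambda_G(d)\qquad\text{for every demand }d.\]
We call it a \emph{cut sparsifier} of quality $Q$ if $\mincut_G(S)\le\mincut_H(S)\le Q\cdot\mincut_G(S)$ for every $S\subseteq T$. The size of $H$ is its number of vertices.
\end{definition}

One may also drop the requirement that the compressed object be a graph. Since we prove lower bounds, we ask very little of such an object.

\begin{definition}[Sketches]
A \emph{flow sketch} of quality $Q$ maps each network $G$ on $T$ to a bit string. Given this string and a demand $d$ with entries in $\{0,1\}$, a fixed decoder must distinguish $\lambda_G(d)\ge1$ from $\lambda_G(d)<1/Q$. A \emph{cut sketch} is defined in the same way with $\mincut_G(S)$ in place of $\lambda_G(d)$. The size of a sketch is the largest length of its strings.
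\end{definition}

A table of all answers is a flow sketch of size at most $2^{k^2}$, or a cut sketch of size $2^k$.

Chuzhoy \cite{Chu12} constructed cut and flow sparsifiers of constant quality and of size $O(C^3)$ and $C^{O(\log\log C)}$ respectively. Here all capacities are at least $1$, and $C$ is the total capacity incident to the terminals, which is not bounded in terms of $k$. Andoni, Gupta and Krauthgamer \cite{AGK14} obtained flow sparsifiers of quality $1+\eps$ and size $\poly(k/\eps)$ for networks whose Steiner vertices are pairwise non-adjacent. For general networks they gave a data structure of size exponential in $\poly(k)$. This line of work leaves the following question open: {\it does every network have a flow sparsifier, or at least a sketch, of constant quality and size $\poly(k)$? Can one even achieve quality $1+\eps$ with size $\poly(k/\eps)$, for flows or for cuts?}

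To the best of our knowledge, superpolynomial lower bounds were known only for exact sparsifiers and for sparsifiers obtained by contracting vertices. In this paper we show that both parts of the question have a negative answer.

\paragraph*{Our results}
Our main theorem concerns flows.

\begin{theorem}\label{thm:flow}
There is a constant $c>0$ such that the following holds for all large $k$ and all $1\le Q\le c(\log k)^{1/3}$. Some network with $k$ terminals has no flow sparsifier of quality $Q$ and size less than $\exp(k^{c/Q^2})$. Every flow sketch of quality $Q$ also has size at least $\exp(k^{c/Q^2})$.
\end{theorem}

Thus, for every constant quality, the optimal size of a flow sketch is $\exp(k^{\Theta(1)})$. Moreover, flow sparsifiers of polynomial or even quasi-polynomial size must have quality $\Omega((\log k)^{1/3})$. Below quality $2$ the lower bound is truly exponential.

\begin{theorem}\label{thm:two}
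For every $0<\delta\le1$ there is $c_\delta>0$ such that, for all large $k$, some network with $k$ terminals has no flow sparsifier of quality $2-\delta$ and size less than $\exp(c_\delta k)$. The same bound holds for flow sketches.
\end{theorem}

Cuts carry less information than multicommodity flows, and they require a different construction.

\begin{theorem}\label{thm:cut}
There are constants $c,\eps_0>0$ such that, for all $k$ and all $1/\sqrt{k}\le\eps\le\eps_0$, some network with $k$ terminals has no cut sparsifier of quality $1+\eps$ and size less than
\[\exp\left(c\cdot\frac{\log(2\eps^2k)}{\eps^2}\right).\]
The same bound holds for cut sketches.
\end{theorem}

For $\eps\ge k^{-1/3}$ this bound is $k^{\Omega(1/\eps^2)}$, so no size bound of the form $f(\eps)\cdot k^{O(1)}$ is possible. For $\eps=1/\sqrt k$ it is $2^{\Omega(k)}$, so the table of all answers is an optimal cut sketch up to the constant in the exponent. For fixed $\eps$, however, Theorem~\ref{thm:cut} gives only a polynomial bound. We do not settle whether \emph{cut} sparsifiers of constant quality and polynomial size exist.

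\paragraph*{Techniques}
We follow the encoding method that Larsen and Nelson \cite{LN17} and Alon and Klartag \cite{AK17} used to prove that the Johnson--Lindenstrauss lemma \cite{JL84} is optimal, and that Bartal, Fandina and Larsen \cite{BFL21} extended to average distortion. One builds a large family $\mathcal P$ of instances, each of which can be identified from approximate answers to queries. A small representation of an instance is then rounded to a short bit string that still identifies the instance, and this string must have at least $\log|\mathcal P|$ bits. In those papers the representation is a low-dimensional embedding, and here it is a sparsifier. As in \cite{BFL21}, some of our guarantees hold only on average: the small exceptional part is set aside, and is either discarded or paid for in full.

In our setting the rounding is easy, and the difficulty is in constructing the family. We need a superpolynomial number of demands $d_\omega$ whose feasibility can be switched on and off independently. We index them by the words $\omega$ of an error-correcting code $\C$, and fix a flow $\phi_\omega$ for each of them in one common graph. For $I\subseteq\C$, the network $G_I$ gives each edge the capacity $\max_{\omega\in I}\phi_\omega(e)$. The demands indexed by $I$ are then feasible. To show that the others are far from feasible, we need for each $\sigma\in\C$ a set of edges that $d_\sigma$ must use heavily, but on which the pointwise \emph{maximum} of all the other flows has a small total. So the other flows must be light on these edges and must also overlap almost completely.

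We achieve this with vertices that are binary matrices, with one row for each codeword. A commodity has to change one column of the matrix, and it can flip an entry of row $\sigma$ only through edges reserved for that row. A single such move may rewrite the entire row, so commodities from all columns can share these edges. Each commodity flips its entries in a random order and keeps the other columns random. The load on an edge, suitably normalized, is then a sum of independent terms, one per column, which lets us bound the maximum over exponentially many flows.

This gives a gap of almost $2$. The loss comes from the edges at the terminals, which are as expensive as the one row change that a commodity is forced to make. To amplify the gap, we place a copy of the construction at each vertex of a graph of large girth and make each commodity traverse $L$ copies. The edges between copies are cheap, but the girth ensures that they create no shortcuts.

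For cuts we again use one binary coordinate for each codeword. The codewords are now nearly orthogonal vectors in $\R^n$, and the terminals are random points of $\R^n$. It turns out that $k$ terminals can sense a direction with advantage $\eps$ when $n$ is of order $\log(2\eps^2k)/\eps^2$. This is the same expression as the optimal Johnson--Lindenstrauss dimension for $k$ points \cite{LN17,AK17,Jai26}.

\paragraph*{Related work}
Hagerup et al.\ \cite{HKNR98} showed that exact cut sparsifiers of size $2^{2^k}$ exist, by recording for each vertex its side in every minimum terminal cut. Our Steiner vertices are indexed by profiles of a similar kind. The closest earlier results to ours are the $2^{\Omega(k)}$ lower bounds for exact cut sparsifiers of Krauthgamer and Rika \cite{KR13} and of Khan and Raghavendra \cite{KR14}. The former includes a counting bound for exact data structures. Exact flow sparsifiers may require unbounded size \cite{KM23}. These results do not give lower bounds for constant quality. Counting arguments have also been used to bound the number of edges in approximate graph sparsifiers \cite{ACK16}.

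For sparsifiers obtained by contraction, Chen and Tan proved strong lower bounds at quality $1+\eps$, both for flows \cite{CT24} and for cuts \cite{CT25}. Chen, Tan and Yang \cite{CTY26} showed that the quality of such flow sparsifiers remains unbounded when a slightly superlinear number of Steiner vertices is allowed. Contraction is a real restriction, as \cite{CT25} demonstrates. Our networks have extremely small capacities, so the results of \cite{Chu12} give no useful upper bound for them.

Two further ingredients have precedents. Graphs with short internal edges and long terminal edges appear in the integrality gap for $0$-extension \cite{CKR05}. The integration by parts in Section~\ref{sec:cut} is related to the linearization arguments used in lower bounds for Lipschitz extension \cite{JL84}, a subject whose connection to sparsifiers was established in \cite{MM10}.

\section{Lower bound for flow sparsifiers}\label{sec:flow}

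In this section we prove Theorem~\ref{thm:flow}. The construction has integer parameters $q\ge3$, $m\ge1$ and $L\ge1$. Its case $L=1$ gives Theorem~\ref{thm:two}, which we deduce in Appendix~\ref{app:two}. We use two standard objects, whose existence is verified in Appendix~\ref{app:objects}.

\begin{claim}\label{clm:code}
There is a code $\C\subseteq[q]^m$ of size $M=\lfloor e^{m/q^3}\rfloor$ in which any two distinct words agree in at most $2m/q$ positions.
\end{claim}

\begin{claim}\label{clm:girth}
For all $\Delta\ge3$ and $g\ge3$ there is a $\Delta$-regular simple graph of girth at least $g$, with at most $8\Delta^{g-1}$ vertices, whose edges can be partitioned into $\Delta$ perfect matchings.
\end{claim}

If $L\ge2$, let $\Gamma$ be the graph of Claim~\ref{clm:girth} with $\Delta=m2^q$ and $g=3L^2$. Label its matchings by the \emph{colors} $(b,a)\in[m]\times\{0,1\}^q$. If $L=1$, let $\Gamma$ be a single vertex. We denote the vertex set of $\Gamma$ by $V$ and call its elements \emph{cells}.

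We consider binary matrices $y$ with rows indexed by $\C$ and columns $y_1,\dots,y_m\in\{0,1\}^{\C}$. For each color $(b,a)$ define a column $u_b(a)$ by
\[u_b(a)_\sigma=a_{\sigma_b}\qquad(\sigma\in\C).\]
Let $e_c$ be the $c$th unit vector of $\{0,1\}^q$. The columns $u_b(a)$ and $u_b(a\oplus e_c)$ differ exactly in the rows of the set $R_{b,c}=\{\sigma\in\C:\sigma_b=c\}$.

\paragraph*{The graph}
There are three kinds of vertices. A \emph{state} is a pair $(v,y)$ of a cell and a matrix. A \emph{hub} is a triple $(v,\sigma,y_{-\sigma})$, where $y_{-\sigma}$ is a matrix with row $\sigma$ deleted. A \emph{terminal} is a triple $(v,b,a)$ of a cell and a color, so $|T|=|V|m2^q$. The edges are as follows.
\begin{itemize}
\item A \emph{terminal edge} joins $(v,b,a)$ to each state $(v,y)$ with $y_b=u_b(a)$.
\item A \emph{$\sigma$-edge} joins each state $(v,y)$ to the hub $(v,\sigma,y_{-\sigma})$.
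\item A \emph{crossing edge} joins $(v,y)$ to $(v',y)$ whenever $vv'$ is an edge of $\Gamma$, its color is $(b,a)$, and $y_b=u_b(a)$.
\end{itemize}

\paragraph*{The demands}
For $\omega\in\C$ put $\flip_\omega(v,b,a)=(v,b,a\oplus e_{\omega_b})$. If $L\ge2$, put $\cross(v,b,a)=(v',b,a)$, where $vv'$ is the edge of color $(b,a)$ at $v$. Both maps are involutions of $T$ without fixed points. The \emph{partner} of a terminal is its image under
\[\flip_\omega\circ(\cross\circ\flip_\omega)^{L-1}.\]
This product is a palindrome of odd length, so it is conjugate to one of the two involutions. It therefore defines a perfect matching of $T$. The demand $d_\omega$ asks for one unit of flow between each pair of partners.

Explicitly, for a terminal $(v,b,a)$ let $a^0=a$, $v^1=v$, and $a^i=a^{i-1}\oplus e_{\omega_b}$, and let $v^{i+1}$ be the neighbor of $v^i$ along the color $(b,a^i)$. The partner of $(v,b,a)$ is $(v^L,b,a^L)$.

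\paragraph*{The flows}
A \emph{transit} of type $(b,a,c)$ is a random sequence of columns. It starts at $u_b(a)$ and flips the entries in $R_{b,c}$ one at a time, in a uniformly random order, ending at $u_b(a\oplus e_c)$. Let $\nu_b$ be the following distribution on columns: choose $a$ and $c$ uniformly, run a transit of type $(b,a,c)$, and output one of its $|R_{b,c}|+1$ columns uniformly at random. For a matrix $y$ write
\[\nu(y)=\prod_{b}\nu_b(y_b),\qquad \nu_{-b}(y)=\prod_{b'\ne b}\nu_{b'}(y_{b'}).\]

In the flow $\phi_\omega$, each terminal $(v,b,a)$ sends half a unit to its partner, distributed according to the following random path. Draw the columns $b'\ne b$ independently from the distributions $\nu_{b'}$, and keep them fixed along the whole path. Enter the cell $v^1$ by the terminal edge that has these columns. For $i=1,\dots,L$, perform a transit of type $(b,a^{i-1},\omega_b)$ on column $b$ inside the cell $v^i$, where a flip in row $\sigma$ uses two $\sigma$-edges and the hub between them. If $i<L$, continue by the crossing edge to $v^{i+1}$. Finally, take the terminal edge to the partner.

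The flow $\phi_\omega$ routes $d_\omega$. We write $\phi_\omega(e)$ for the total load that it puts on an edge $e$, counting both directions.

\paragraph*{The family}
For $I\subseteq\C$, let $G_I$ be the above graph with capacities
\[c_I(e)=\max_{\omega\in I}\phi_\omega(e),\]
where the maximum over the empty set is $0$. Our family is $\mathcal P=\{G_I: I\subseteq\C\}$. We will show that $I$ can be recovered from rough estimates of the values $\lambda_{G_I}(d_\omega)$.

We start by computing the loads. For $\sigma\in\C$ and $b\in[m]$, define one more distribution $w_{b,\sigma}$ on columns. Choose $a$ uniformly and run a transit of type $(b,a,\sigma_b)$. This transit flips row $\sigma$ exactly once. Output the column just before or just after that flip, each with probability $1/2$.

\begin{lemma}\label{lem:loads}
In every $G_I$, the terminal edges have total capacity at most $|T|$, and the crossing edges have total capacity at most $(L-1)|T|/2$. For the $\sigma$-edge $e$ at a state $(v,y)$ we have
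\begin{equation}\label{eq:load}
\phi_\omega(e)=L2^q\sum_{b:\ \omega_b=\sigma_b}\nu_{-b}(y)\,w_{b,\sigma}(y_b).
\end{equation}
\end{lemma}

\begin{proof}
The maps $\flip_\omega$ and $\cross$ permute $T$. Hence, in each of the $L$ rounds, every triple $(v,b,a)$ is the starting point of exactly one transit and the end point of exactly one transit, and each transit carries half a unit.

It follows that the terminal edge from $(v,b,a)$ to $(v,y)$ has load $\nu_{-b}(y)$. Likewise, a crossing edge of color $(b,a)$ at the matrix $y$ has load $(L-1)\nu_{-b}(y)$. These loads do not depend on $\omega$. The numbers $\nu_{-b}(y)$ sum to $1$ over the matrices with a prescribed column $b$. There are $|T|$ terminals, and for $L\ge2$ the graph $\Gamma$ has $|T|/2$ edges. This proves the first assertion.

A transit on column $b$ flips row $\sigma$ if and only if $\omega_b=\sigma_b$. In that case it uses the $\sigma$-edges at the two states immediately before and after the flip. Summed over the $2^q$ choices of $a$, the probability that one of these two states has matrix $y$ is $2^{q+1}\nu_{-b}(y)w_{b,\sigma}(y_b)$. Multiplying by $L/2$ gives \eqref{eq:load}.
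\end{proof}

The flow $\phi_\sigma$ puts a total load of $L|T|$ on the $\sigma$-edges. The next lemma is the main step of the proof. It shows that a small fraction of this amount is enough capacity to accommodate any one of the other flows.

\begin{lemma}\label{lem:capacity}
If $\sigma\notin I$, then the $\sigma$-edges of $G_I$ have total capacity at most $9L|T|/q$.
\end{lemma}

\begin{proof}
Fix $b$, write $w_b=w_{b,\sigma}$, and let $n=|R_{b,\sigma_b}|\ge1$. In the experiment that defines $w_b$, the position $\ell$ of row $\sigma$ in the random order is uniform on $\{1,\dots,n\}$. Call $\ell$ \emph{exceptional} if $\min\{\ell,n+1-\ell\}<(n+1)/q$. This happens with probability at most $2(n+1)/(qn)\le4/q$. Write $w_b=w_b'+w_b''$, where $w_b''$ is the contribution of the exceptional positions. Then $w_b''$ has total mass at most $4/q$. We claim that
\begin{equation}\label{eq:ratio}
w_b'(u)\le\frac{q^2}{2}\,\nu_b(u)\qquad\text{for every column }u.
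\end{equation}

To see this, fix $a$, and suppose that the transit of type $(b,a,\sigma_b)$ visits $u$ with probability $P>0$. The column $u$ determines which rows have been flipped at that moment. Let $h$ be their number. Conditioned on the visit, the first $h$ rows are in uniformly random order, and so are the last $n-h$ rows.
\begin{itemize}
\item If $\sigma$ is among the first $h$ rows, then $u$ is adjacent to the flip of $\sigma$ exactly when $\ell=h$. This has conditional probability $1/h=1/\ell$.
\item Otherwise, $u$ is adjacent to that flip exactly when $\ell=h+1$. This has conditional probability $1/(n-h)=1/(n+1-\ell)$.
\end{itemize}
If the relevant value of $\ell$ is not exceptional, the conditional probability is at most $q/(n+1)$ in both cases. So this choice of $a$ contributes at most $2^{-q}\cdot\frac12\cdot\frac{Pq}{n+1}$ to $w_b'(u)$. The choice $(a,\sigma_b)$ contributes $2^{-q}\cdot\frac1q\cdot\frac{P}{n+1}$ to $\nu_b(u)$. Summing over $a$ proves \eqref{eq:ratio}.

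Now draw $y$ from $\nu$, and put $Z_b=w_b'(y_b)/\nu_b(y_b)$ and $t=q^2/2$. The variables $Z_1,\dots,Z_m$ are independent, take values in $[0,t]$, and have expectations at most $1$. Since $e^s\le1+2s$ on $[0,1]$, we have $\E e^{Z_b/t}\le e^{2/t}$. For $\omega\ne\sigma$, the set $A_\omega=\{b:\omega_b=\sigma_b\}$ has at most $2m/q$ elements. We may assume that $I$ is nonempty. By Jensen's inequality,
\[
\E\max_{\omega\in I}\sum_{b\in A_\omega}Z_b
\le t\ln\sum_{\omega\in I}\prod_{b\in A_\omega}\E e^{Z_b/t}
\le t\ln M+\frac{4m}{q}\le\frac{m}{2q}+\frac{4m}{q}.
\]

We substitute $w_b=w_b'+w_b''$ in \eqref{eq:load}, and pay for the exceptional parts of all $m$ columns regardless of $\omega$. The $\sigma$-edges of a single cell then have total capacity at most
\[
L2^q\left(\E\max_{\omega\in I}\sum_{b\in A_\omega}Z_b+\sum_{b=1}^m\sum_u w_b''(u)\right)
\le L2^q\left(\frac{m}{2q}+\frac{4m}{q}+\frac{4m}{q}\right)\le\frac{9Lm2^q}{q}.
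\]
Summing over the cells completes the proof.
\end{proof}

It remains to show that no routing of $d_\sigma$ can avoid these edges cheaply. Define a length function $\mathrm{len}_\sigma$ that equals $1$ on terminal edges and $\sigma$-edges, $1/L$ on crossing edges, and $0$ on all other edges.

\begin{lemma}\label{lem:distance}
Every path between two partners of the demand $d_\sigma$ has $\mathrm{len}_\sigma$-length at least $2L+2$.
\end{lemma}

\begin{proof}
Consider a path from $(v^1,b,a^0)$ to its partner $(v^L,b,a^L)$. Its first and last edges are terminal edges and contribute $2$. If the path has at least $2L^2$ crossing edges we are done, so assume that it has fewer.

Only crossing edges change the cell. Hence they trace a walk $W$ in $\Gamma$ from $v^1$ to $v^L$, of length less than $2L^2$. Repeatedly delete pairs of consecutive steps that traverse the same edge back and forth, until a non-backtracking walk $W'$ remains. The walk $W_0=(v^1,\dots,v^L)$ is also non-backtracking, because consecutive edges have different colors. If $W'\ne W_0$, then their union contains a cycle, since non-backtracking walks in a forest are determined by their endpoints. This cycle has fewer than $2L^2+L\le3L^2$ edges, which contradicts the girth of $\Gamma$. So $W'=W_0$, and $W$ contains the steps of $W_0$ as a subsequence. For $L=1$ this conclusion is trivial.

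The $i$th edge of $W_0$ has color $(b,a^i)$, so it can only be crossed at a matrix with $y_b=u_b(a^i)$. In addition, the first state on the path has $y_b=u_b(a^0)$, and the last state has $y_b=u_b(a^L)$. The entry of $u_b(a^i)$ in row $\sigma$ is $a^i_{\sigma_b}$, and it alternates with $i$. Therefore the matrix entry in row $\sigma$ and column $b$ changes at least $L$ times along the path.

Crossing edges and the hubs of the other rows preserve this entry. So each change happens on passing through a hub of row $\sigma$ or through an intermediate terminal. Each such passage uses two edges of length $1$, and together they contribute at least $2L$.
\end{proof}

The three lemmas together give the gap that we will decode.

\begin{corollary}\label{cor:gap}
Let $I\subseteq\C$ and $\sigma\in\C$. If $\sigma\in I$, then $\lambda_{G_I}(d_\sigma)\ge1$. If $\sigma\notin I$, then
\[\lambda_{G_I}(d_\sigma)\le\beta:=\frac1{L+1}\left(1+\frac{9L}{q}+\frac{L-1}{2L}\right).\]
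\end{corollary}

\begin{proof}
If $\sigma\in I$, the flow $\phi_\sigma$ respects the capacities. Suppose that $\sigma\notin I$ and that $\lambda d_\sigma$ can be routed. There are $|T|/2$ pairs of partners, so Lemma~\ref{lem:distance}, followed by Lemmas~\ref{lem:loads} and~\ref{lem:capacity}, gives
\[\lambda\cdot\frac{|T|}2\cdot(2L+2)\le\sum_e c_I(e)\,\mathrm{len}_\sigma(e)\le|T|+\frac{9L|T|}{q}+\frac{(L-1)|T|}{2L}.\qedhere\]
\end{proof}

If $|T|<k$, we add isolated terminals so that every $G_I$ has exactly $k$ terminals. The corollary is unaffected.

\subsection{Encoding algorithm}\label{sec:encoding}

Suppose that $Q\beta<1-\xi$ for some $0<\xi<1$, and that every $G_I$ has a flow sparsifier $H_I$ of quality $Q$ with at most $N$ vertices. Note that $N\ge k$. By adding isolated vertices and merging parallel edges, we may regard all the $H_I$ as capacity functions on the pairs of one fixed set of $N$ vertices.

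Replace every capacity of $H_I$ that exceeds $k$ by $k$. Then round every capacity up to a multiple of $\xi/N^2$, and call the result $\widetilde H_I$. The encoding of $I$ is the list of these $\binom N2$ rounded capacities. Each of them has at most $kN^2/\xi+2\le3N^3/\xi$ possible values, so the encoding takes at most $N^2\log_2(3N^3/\xi)$ bits.

\subsection{Decoding algorithm}\label{sec:decoding}

The decoder reconstructs $\widetilde H_I$ and outputs the set of all $\sigma\in\C$ for which $d_\sigma$ can be routed in $\widetilde H_I$. We check that this set is $I$.

If $\sigma\in I$, then $d_\sigma$ can be routed in $H_I$. A routing along simple paths puts a load of at most $k/2$ on each edge, so it is also feasible in $\widetilde H_I$.

Conversely, suppose that $d_\sigma$ can be routed in $\widetilde H_I$, again along simple paths. Go over the edges one by one. Whenever the load of an edge exceeds its capacity in $H_I$, remove the excess from the paths that use it. This removes at most $\xi/N^2$ units for each edge, and at most $\xi$ units in total. Every pair of partners retains at least $1-\xi$ units, so $\lambda_{H_I}(d_\sigma)\ge1-\xi>Q\beta$. Thus $\lambda_{G_I}(d_\sigma)>\beta$, and Corollary~\ref{cor:gap} shows that $\sigma\in I$.

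A flow sketch of quality $Q$ needs no rounding. Since $\beta<1/Q$, its answers to the demands $d_\sigma$ determine $I$ directly.

\subsection{Deducing the lower bound}\label{sec:deduce}

There are $2^M$ sets $I$, and their encodings are distinct. Hence, whenever $|T|\le k$ and $Q\beta<1-\xi$, every flow sketch of quality $Q$ has size at least $M-1$, and the sparsifier size $N$ satisfies
\begin{equation}\label{eq:count}
N^2\log_2(3N^3/\xi)\ge M.
\end{equation}
For fixed $\xi$ and large $k$ the logarithm is at most $N$, so $N\ge M^{1/3}$.

Given $k$ and $Q$, we choose
\[L=\lceil4Q\rceil,\qquad q=18L,\qquad \xi=\tfrac14,\qquad X=k^{1/(80Q^2)},\qquad m=\lfloor X/2^q\rfloor.\]
Then $\beta\le2/(L+1)<1/(2Q)$, so $Q\beta<1-\xi$. Since $L\le5Q$, we have $q\le90Q$ and $g=3L^2\le75Q^2$. The degree $\Delta=m2^q$ is at most $X$, so for large $k$,
\[|T|=|V|\Delta\le8\Delta^g\le8k^{15/16}\le k.\]

The assumption $Q\le c(\log k)^{1/3}$ gives $\log X\ge Q/(80c^3)$. If $c$ is small enough, then $2^qq^3\le2^{270Q}\le\sqrt X/2$. In particular $m\ge1$, and
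\[\frac m{q^3}\ge\frac{X}{2\cdot2^qq^3}\ge\sqrt X.\]
Therefore $M\ge\lfloor e^{\sqrt X}\rfloor$. For small $c$ the number $X$ is large, so both $M^{1/3}$ and $M-1$ are at least $\exp(X^{1/4})=\exp(k^{1/(320Q^2)})$. This proves Theorem~\ref{thm:flow}.

\section{Lower bound for cut sparsifiers}\label{sec:cut}

We now prove Theorem~\ref{thm:cut}. The plan is the same as in Section~\ref{sec:flow}: we construct queries indexed by a code $\C$, and networks $G_I$ whose answers reveal the subset $I\subseteq\C$. Assume that $1/\sqrt k\le\eps\le\eps_0\le1/40$, and put
\[\rho=20\eps\le\frac12,\qquad n=\left\lfloor\frac{\ln(2\eps^2k)}{2\rho^2}\right\rfloor.\]
By choosing $\eps_0$ small, we may assume that $n$ and $k$ exceed any given constant.

Throughout this section $x$ is a standard Gaussian vector in $\R^n$. We write $\varphi$ and $\Phi$ for the standard normal density and distribution function on $\R$. For $t\in\R^n$, let $p_t$ be the density of $\rho t+\sqrt{1-\rho^2}\,x$ with respect to the standard Gaussian measure. In particular, $\E p_t(x)=1$.

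The terminals are $1,\dots,k$, and they will be associated with points $t_1,\dots,t_k\in\R^n$. For a unit vector $\omega$ define
\[S_\omega=\{i:\inp{t_i}{\omega}\ge0\},\qquad r_\omega(x)=\frac1k\sum_{i=1}^k\sign\inp{t_i}{\omega}\cdot p_{t_i}(x),\]
with $\sign 0=1$. Finally, let $\Lambda(s)=2\Phi\big(\rho s/\sqrt{1-\rho^2}\big)-1$. Our first lemma says that $k$ terminals suffice to make $r_\omega(x)$ close to a function of $\inp x\omega$ alone, for many directions $\omega$.

\begin{lemma}\label{lem:terminals}
There are points $t_1,\dots,t_k$ and a set $\C$ of at least $\frac12\lfloor e^{n/64}\rfloor$ unit vectors such that $|\inp\omega\sigma|\le1/4$ for all distinct $\omega,\sigma\in\C$, and
\[\E\big|r_\omega(x)-\Lambda(\inp x\omega)\big|\le2\eps\qquad\text{for every }\omega\in\C.\]
\end{lemma}

\begin{proof}
By Hoeffding's inequality, two random vectors from $\{\pm1/\sqrt n\}^n$ have inner product larger than $1/4$ in absolute value with probability at most $2e^{-n/32}$. A union bound gives a set $\C_0$ of $\lfloor e^{n/64}\rfloor$ unit vectors with the required inner products.

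Choose $t_1,\dots,t_k$ as independent standard Gaussian vectors. For such a vector $t$, the function $p_t(x)$ is the joint density of a pair of $\rho$-correlated standard Gaussian vectors with respect to the product of their laws. Consequently,
\[\E_t\big[\sign\inp t\omega\cdot p_t(x)\big]=\Lambda(\inp x\omega),\qquad \E_t\E_x\,p_t(x)^2=(1-\rho^2)^{-n}.\]
The first identity holds because in the correlated pair, given $x$, the variable $\inp t\omega$ is normal with mean $\rho\inp x\omega$ and variance $1-\rho^2$. The second follows from Mehler's formula, which gives $\sum_{j\ge0}\rho^{2j}$ in each coordinate. Since $r_\omega(x)$ is an average of $k$ independent terms,
\[\E_{t_1,\dots,t_k}\E_x\big(r_\omega(x)-\Lambda(\inp x\omega)\big)^2\le\frac{(1-\rho^2)^{-n}}k\le\frac{e^{2\rho^2n}}k\le2\eps^2.\]
By Markov's inequality, each $\omega\in\C_0$ has mean square error at most $4\eps^2$ with probability at least $1/2$. So for some choice of the points this holds for at least half of $\C_0$. Let $\C$ consist of these vectors, and apply the Cauchy--Schwarz inequality.
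\end{proof}

Fix $I\subseteq\C$ and let $J=\C\setminus I$. The Steiner vertices of $G_I$ are the points $y$ of the cube $\{\pm1\}^J$. For $x\in\R^n$, let $\pi_x$ be the product distribution on this cube in which $y_\sigma=1$ with probability $\Phi(\inp x\sigma)$. We also write $\pi_x(y_{-\sigma})$ for the probability of the coordinates other than $\sigma$. The edges are as follows.
\begin{itemize}
\item Terminal $i$ is joined to each $y$ by an edge of capacity $\frac1k\E[p_{t_i}(x)\,\pi_x(y)]$.
\item Two points that differ only in coordinate $\sigma$, and have common part $y_{-\sigma}$, are joined by an edge of capacity $\frac\rho4\E[\varphi(\inp x\sigma)\,\pi_x(y_{-\sigma})]$.
\end{itemize}

\begin{lemma}\label{lem:cutgap}
If $\omega\in I$, then $\mincut_{G_I}(S_\omega)\ge\frac12-\eps$. If $\omega\in J$, then $\mincut_{G_I}(S_\omega)\le\frac12-2\eps$.
\end{lemma}

\begin{proof}
A cut that separates $S_\omega$ from the other terminals is specified by a function $f:\{\pm1\}^J\to\{\pm1\}$, where $+1$ denotes the side of $S_\omega$. Let $F(x)$ be the expectation of $f$ under $\pi_x$. Let $\gamma_\sigma(x)$ be the probability under $\pi_x$ that flipping coordinate $\sigma$ changes $f$. The capacity of the cut is
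\[\frac12-\frac12\E[F(x)r_\omega(x)]+B(f),\qquad\text{where}\quad B(f)=\frac\rho4\sum_{\sigma\in J}\E[\varphi(\inp x\sigma)\gamma_\sigma(x)].\]
Write $s=\inp x\omega$. Since $|F|\le1$, Lemma~\ref{lem:terminals} shows that this capacity is within $\eps$ of
\begin{equation}\label{eq:cutvalue}
\frac12-\frac12\E[F(x)\Lambda(s)]+B(f).
\end{equation}

Suppose first that $\omega\in I$, so that $|\inp\sigma\omega|\le1/4$ for all $\sigma\in J$. The function $F$ is multilinear in the probabilities $\Phi(\inp x\sigma)$, and its partial derivative with respect to the probability of coordinate $\sigma$ is at most $2\gamma_\sigma(x)$ in absolute value. By the chain rule, its derivative in the direction $\omega$ satisfies
\[|\partial_\omega F(x)|\le\sum_{\sigma\in J}|\inp\sigma\omega|\,\varphi(\inp x\sigma)\cdot2\gamma_\sigma(x)\le\frac12\sum_{\sigma\in J}\varphi(\inp x\sigma)\gamma_\sigma(x).\]
Define $\tau(s)=\varphi(s)^{-1}\int_s^\infty\Lambda(z)\varphi(z)\,dz$. The function $\Lambda$ is odd. Because $\rho\le1/2$, we also have $0\le\Lambda(z)\le\rho z$ for $z\ge0$. Hence $\tau$ is even and $0\le\tau\le\rho$. As $(\tau\varphi)'=-\Lambda\varphi$, integration by parts in the direction $\omega$ gives
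\[\frac12\E[F(x)\Lambda(s)]=\frac12\E[\tau(s)\,\partial_\omega F(x)]\le\frac\rho2\E|\partial_\omega F(x)|\le B(f).\]
So \eqref{eq:cutvalue} is at least $1/2$ for every $f$, which proves the first assertion.

Suppose now that $\omega\in J$, and take $f(y)=y_\omega$. Then $F(x)=2\Phi(s)-1$ and
\[B(f)=\frac\rho4\E\varphi(s)=\frac{\rho}{8\sqrt\pi}\le1.5\eps.\]
Let $z_1,z_2$ be standard normal variables, independent of each other and of $s$. Given $s$, the conditional expectations of $\sign(s+z_1)$ and $\sign(\rho s+\sqrt{1-\rho^2}z_2)$ are $F(x)$ and $\Lambda(s)$. The two Gaussian variables inside the signs have correlation $\rho/\sqrt2$. By Sheppard's formula,
\[\E[F(x)\Lambda(s)]=\frac2\pi\arcsin\frac\rho{\sqrt2}\ge\frac{\sqrt2}\pi\rho\ge9\eps.\]
The capacity of this cut is therefore at most $\frac12-4.5\eps+1.5\eps+\eps=\frac12-2\eps$.
\end{proof}

From now on we multiply all capacities of $G_I$ by $(\frac12-\eps)^{-1}$. Since $(1-4\eps)/(1-2\eps)\le1-2\eps$, we obtain the following.

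\begin{corollary}\label{cor:cutgap}
For $I\subseteq\C$ and $\omega\in\C$, we have $\mincut_{G_I}(S_\omega)\ge1$ if $\omega\in I$, and $\mincut_{G_I}(S_\omega)\le1-2\eps$ if $\omega\notin I$.
\end{corollary}

\subsection{Encoding and decoding}

Suppose that every $G_I$ has a cut sparsifier $H_I$ of quality $1+\eps$ with at most $N$ vertices. We proceed as in Section~\ref{sec:encoding}, except that we truncate the capacities at $1$ and round them up to multiples of $\eps/N^2$. The rounded network $\widetilde H_I$ is described by at most $N^2\log_2(3N^2/\eps)$ bits.

A cut of capacity at least $1$ in $H_I$ still has capacity at least $1$ in $\widetilde H_I$, and the capacity of any cut increases by at most $\eps/2$. If $\omega\in I$, then $\mincut_{\widetilde H_I}(S_\omega)\ge1$. If $\omega\notin I$, then
\[\mincut_{\widetilde H_I}(S_\omega)\le(1+\eps)(1-2\eps)+\eps/2<1.\]
So $\widetilde H_I$ determines $I$. A cut sketch of quality $1+\eps$ determines $I$ as well, because $1-2\eps<1/(1+\eps)$.

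\subsection{Deducing the lower bound}

There are $2^{|\C|}$ choices of $I$. Hence every cut sketch of quality $1+\eps$ has size at least $|\C|-1$, and $N^2\log_2(3N^2/\eps)\ge|\C|$. Since $1/\eps\le\sqrt k\le N$ and $k$ is large, the latter inequality gives $N\ge|\C|^{1/3}$. By Lemma~\ref{lem:terminals} and the choice of $n$,
\[|\C|\ge\frac12\lfloor e^{n/64}\rfloor=\exp\left(\Omega\left(\frac{\log(2\eps^2k)}{\eps^2}\right)\right).\]
This proves Theorem~\ref{thm:cut}.

\appendix

\section{Codes and graphs of large girth}\label{app:objects}

\begin{proof}[Proof of Claim~\ref{clm:code}]
Choose $M$ words of $[q]^m$ independently and uniformly. The number of positions in which two of them agree is binomial with mean $m/q$. By the Chernoff bound, it exceeds $2m/q$ with probability at most $e^{-m/(3q)}$. Since $q\ge3$, we have $M^2\le e^{2m/q^3}\le e^{m/(3q)}$. So with positive probability no pair of words agrees in more than $2m/q$ positions. The words are then distinct, because $2m/q<m$.
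\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:girth}]
Erd\H{o}s and Sachs \cite{ES63} proved that for all $\Delta\ge3$ and $g\ge3$ there is a $\Delta$-regular simple graph of girth at least $g$ with at most $4\Delta^{g-1}$ vertices. Its bipartite double cover has twice as many vertices and is again $\Delta$-regular. A cycle in the cover projects to a closed non-backtracking walk of the same length, so the cover also has girth at least $g$. By K\H{o}nig's theorem, the edges of a $\Delta$-regular bipartite graph can be partitioned into $\Delta$ perfect matchings.
\end{proof}

\section{Flow sparsifiers of quality below two}\label{app:two}

When $L=1$ there is a single cell, so the number of terminals is linear in the length of the code. This gives the exponential bound of Theorem~\ref{thm:two}.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Apply the construction of Section~\ref{sec:flow} with
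\[L=1,\qquad q=\lceil36/\delta\rceil,\qquad m=\lfloor k/2^q\rfloor.\]
Then $|T|=m2^q\le k$, and Corollary~\ref{cor:gap} holds with $\beta=(1+9/q)/2\le(1+\delta/4)/2$. For $Q=2-\delta$ we get
\[Q\beta\le(1-\delta/2)(1+\delta/4)\le1-\delta/4.\]
So the encoding and decoding of Sections~\ref{sec:encoding} and~\ref{sec:decoding} work with $\xi=\delta/8$. By \eqref{eq:count}, for large $k$ some $G_I$ has no flow sparsifier of quality $2-\delta$ and size less than $M^{1/3}$. Every flow sketch of this quality has size at least $M-1$. Since $q$ depends only on $\delta$, we have $M=\lfloor e^{m/q^3}\rfloor=\exp(\Omega_\delta(k))$, which completes the proof.
\end{proof}

\end{document}
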